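\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,22cm},centering]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Gm}{\mathbb G}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rr}{\mathsf r}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
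\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}

\title{Smoluchowski dynamics and Kramers' law from hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A sphere moves in a smooth external potential and collides elastically with a dilute gas of about $N$ identical spheres at equilibrium. The dynamics contains no noise. We prove that the position of the sphere follows the overdamped Langevin equation, with Einstein's relation between mobility and diffusion, when the Knudsen number is a small negative power of $N$. The approximation lasts long enough for the sphere to cross barriers of height $c\log N$, and we deduce the Eyring--Kramers formula for the escape rate, prefactor included. The external force destroys the dispersing property of the hard-sphere flow. We compensate for this with a Poincar\'e inequality along the collision graph.
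\end{abstract}

\maketitle

\section{Introduction}

\subsection{General overview}
Let $d\ge2$ and consider identical hard spheres of diameter $\e$ in the torus $\T^d_\ell:=(\R/\ell\Z)^d$. One sphere, with label $0$, is tagged and feels an external force,
\begin{equation}\label{eq:newton}
\dot x_0=v_0,\qquad \dot v_0=F(x_0),\qquad F(x):=-\tfrac h\ell(\nabla U)(\tfrac x\ell).
\end{equation}
Here $U\in C^\infty(\T^d)$ is fixed, and $h\ge0$ is the strength of the potential in units of the temperature. The other spheres move on straight lines. When two spheres with velocities $v,v_*$ touch, the second being at $\e\nu$ from the first, their velocities become
\[v'=v-((v-v_*)\cdot\nu)\nu,\qquad v_*'=v_*+((v-v_*)\cdot\nu)\nu.\]
The density of the gas is about $\e^{1-d}$. The mean free path is then of order one, the Knudsen number is $1/\ell$, and there are about $N=\e^{1-d}\ell^d$ particles.

According to kinetic theory, the tagged particle behaves like the Markov process with generator
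\begin{equation}\label{eq:gen}
\Gc:=v\cdot\nabla_x+F\cdot\nabla_v+\Lc,\qquad \Lc\psi(v):=\int\big(\psi(v')-\psi(v)\big)\,d\Bc_v,
\end{equation}
where $d\Bc_v:=((v-v_*)\cdot\nu)_+M(v_*)\,d\nu\,dv_*$ and $M$ is the standard Gaussian density. On times of order $\ell^2$, the rescaled position should then follow the diffusion
\begin{equation}\label{eq:sde}
dY=-\kappa h\nabla U(Y)\,d\tau+\sqrt{2\kappa}\,dB,\qquad \kappa:=\tfrac1d\int v\cdot\big((-\Lc)^{-1}v\big)\,M\,dv,
\end{equation}
whose law solves the Smoluchowski equation. That the same constant $\kappa$ appears in both terms is Einstein's relation~\cite{Einstein}. For large $h$, the particle stays in a well of $U$ for a time that is exponential in $h$, and it escapes at the rate predicted by Kramers~\cite{Kramers}.

\medskip
The steps that start from a stochastic model are well understood. We refer to~\cite{Poupaud} for drift-diffusion limits of linear kinetic equations, and to~\cite{BGK,HKN} for the Eyring--Kramers formula. The classical derivations from mechanics use a bath without internal collisions, such as harmonic oscillators~\cite{FKM} or an ideal gas~\cite{DGL,CD}; see~\cite{LR} for the Einstein relation in other models.

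For the interacting gas, the linear Boltzmann equation was obtained in~\cite{BLLS} from Lanford's theorem~\cite{Lanford}. The work closest to ours is that of Bodineau, Gallagher, and Saint-Raymond~\cite{BGSR}, who derived Brownian motion without external force for $\ell\ll(\log\log N)^{1/2}$. Later quantitative results on long times, including~\cite{DHM,Fougeres}, also stop at a power of $\log\log N$ mean free times, while polynomial times are available for fixed scatterers~\cite{LT}. On doubly logarithmic times, one could at best see barriers of height $\log\log\log N$. We know of no derivation of~\eqref{eq:sde} with a general potential, or of Kramers' rate, from an interacting Hamiltonian gas. There are two obstacles.
\begin{enumerate}[$\bullet$]
\item Expansions in collision trees control at most about $\log N$ mean free times, after which the history of the tagged particle involves all particles within reach. We show instead, by shadowing, that tiny random kicks hardly change the law of the trajectory. It then suffices to study windows of logarithmic length.
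\item Shadowing relies on the fact that hard spheres disperse nearby trajectories. An external force, even a constant one, destroys this property. Moreover, a potential well is a focusing region, and the particle stays in it for many periods of the free oscillation. We show that collisions tie the tagged particle to so many others that this focusing is too weak to matter.
\end{enumerate}

\subsection{Main results}
Let $\Gm$ be the grand-canonical Gibbs measure of the gas, that is, the Poisson process with intensity $\mm(dx\,dv):=\e^{1-d}M(v)\,dx\,dv$ conditioned on the absence of overlaps. Let $\pi$ be the probability measure proportional to $e^{-hU(x/\ell)}M(v)\,dx\,dv$. The initial law $\Pm$ of the whole system is $\pi\otimes\Gm$, conditioned on the tagged sphere overlapping no other. The flow is defined almost everywhere and preserves $\Pm$; the argument of~\cite{Alexander,CIP} is not affected by a smooth force. We set
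\[y_\e(\tau):=\ell^{-1}x_0(\ell^2\tau)\in\T^d,\]
and we denote by $Y$ the stationary solution of~\eqref{eq:sde}.

\begin{theorem}[Smoluchowski limit]\label{th:main}
There is $\alpha_0>0$, depending only on $d$, with the following property. Let $0<\alpha\le\alpha_0$, $\ell=\e^{-\alpha}$, and $0\le h\le(\log\ell)^2$. Then, for all $p\ge0$, all $0\le\tau_0\le\ldots\le\tau_p\le\ell^{1/10}$, and all $\phi_0,\ldots,\phi_p\in C^4(\T^d)$,
\[\Big|\E\prod_{i=0}^p\phi_i(y_\e(\tau_i))-\E\prod_{i=0}^p\phi_i(Y(\tau_i))\Big|\,\le\,C\ell^{-1/2}\prod_{i=0}^p\|\phi_i\|_{C^4},\]
where $C$ depends only on $d,U,\alpha,p$.
\end{theorem}

The factor $\phi_0$ at $\tau_0=0$ lets the tagged particle start away from equilibrium. For fixed $h$ and any smooth initial density, the density of $y_\e(\tau)$ thus converges weakly to the solution of $\partial_\tau\rho=\kappa\nabla\cdot(\nabla\rho+h\rho\nabla U)$. Since both $h$ and $\tau$ may diverge, the theorem also covers activated transitions.

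\begin{maincor}[Eyring--Kramers law]\label{cor:kramers}
Let $U$ be a Morse function with distinct critical values and exactly two local minima $y_1,y_2$, with $U(y_1)>U(y_2)$. Let $y_*$ be the saddle point at which the two wells merge, let $-\mu_*$ be the negative eigenvalue of $\nabla^2U(y_*)$, and set
\[\lambda_h:=\frac{\kappa h\mu_*}{2\pi}\sqrt{\frac{\det\nabla^2U(y_1)}{|\det\nabla^2U(y_*)|}}\;e^{-h(U(y_*)-U(y_1))}.\]
Let $\varphi:\T^d\to[0,1]$ be smooth, equal to $1$ near $y_1$, and such that $y_1$ is the only minimizer of $U$ on its support. Let $\e\to0$ and $h\to\infty$, with $\ell=\e^{-\alpha}$ as above and $h\operatorname{osc}U\le\frac1{11}\log\ell$. Then, for all $\tau\ge0$,
\[\frac{\E\big[\varphi(y_\e(0))\,\varphi(y_\e(\tau/\lambda_h))\big]}{\E\big[\varphi(y_\e(0))\big]}\ \longrightarrow\ e^{-\tau}.\]
\end{maincor}

In other words, the population of the shallow well decays exponentially at Kramers' rate. Both results concern finite-dimensional distributions. The exponent $\alpha_0$ is small, and we do not treat a gas at fixed volume fraction.

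Several tools are borrowed. The quadratic form of Section~\ref{sec:focus} is that of Sinai, Chernov, and Wojtkowski~\cite{SC,Wojtkowski}. Shadowing is a classical way to handle random perturbations of hyperbolic systems~\cite{Kifer}, and we keep orbits away from singularities in the manner of~\cite{KS}. The averaging of covectors in Section~\ref{sec:pin} resembles the averaging process of~\cite{AL}. We detach the past by the Cauchy--Schwarz inequality under the invariant measure, as in~\cite{BGSS}, and we then use two copies of the process in the same environment, as in~\cite{BS}.

\medskip\noindent
{\bf Outline of the paper.}
Section~\ref{sec:local} studies the effect of inserting a particle into the gas, over logarithmic times. Section~\ref{sec:formal} builds the test functions for the diffusion limit and identifies the focusing terms. In Section~\ref{sec:shadow} we control those terms and compare the dynamics with a kicked version of itself. Section~\ref{sec:markov} shows that the kicked dynamics loses memory and concludes the proofs.

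\medskip\noindent
{\bf Notation.}
\begin{enumerate}[$\bullet$]
\item We set $\Lambda:=\log\frac1\e$, we assume $\alpha\le\frac1{10}$, and we take $\e$ small enough depending on $d,U,\alpha$. In particular, $|F|+|\nabla F|\le\Lambda^{-3}$.
\item Constants $c>0$ and exponents of $\Lambda$ depend only on $d$. Multiplicative constants $C$ may also depend on $U$ and $\alpha$, except for the growth rates $C_0,C_1$ below.
\item $(P_t)$ is the Markov semigroup generated by $\Gc$. It preserves $\pi$. We write $\Ac:=\kappa(\triangle-h\nabla U\cdot\nabla)$ and $\langle v\rangle:=(1+|v|^2)^{1/2}$.
\item Distances between laws are measured in total variation.
\end{enumerate}

\section{Particle insertions on logarithmic timescales}\label{sec:local}

All that we need on time windows of length comparable to $\Lambda$ is obtained by inserting one or two particles into a gas $\omega$ with law $\Gm$ and examining their first collision.

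\subsection{Equilibrium identities}
A \emph{state} $a$ is a point of phase space together with a type, gas or tagged. Its \emph{flight} $(a_s)$ is its motion in the absence of collisions. In this section, a tagged state may also carry a kick: at one prescribed time, a prescribed vector of length at most $\e$ is added to its velocity. The kick is part of the flight, and all bounds are uniform in it. Flights of duration $s\le2\Lambda$ satisfy
\begin{equation}\label{eq:flight}
|v_s-v|\le C\Lambda^{-2},\qquad\partial_vx_s=s\big(\Id+O(\Lambda^{-1})\big).
\end{equation}
Speeds will be $O(\Lambda)$. Displacements are thus much smaller than $\ell$, and periodic images play no role.

We write $a\sim\omega$ if $a$ overlaps no sphere of $\omega$. This fails with probability at most $C\e$. The Gibbs measure satisfies the identity~\cite{NZ}
\[\E\sum_{k\in\omega}H(\omega\setminus k,k)=\int\E\big[\mathbf 1_{k\sim\omega}H(\omega,k)\big]\,\mm(dk).\]
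Let the gas evolve on its own, and let $(x(s),v(s))$ be a prescribed flight. Combining the above with the invariance of $\Gm$ gives the usual flux formula (see~\cite[Chapter~4]{CIP}): summing over the times $s\le t$ at which a particle $k$ enters the ball $B(x(s),\e)$,
\begin{equation}\label{eq:flux}
\E\sum H(s,\omega_s\setminus k,k)=\int_0^t\!\!\int\E\big[\mathbf 1_{k\sim\omega}H(s,\omega,k)\big]\,d\Bc_{v(s)}\,ds,
\end{equation}
where $k=(x(s)+\e\nu,v_*)$ on the right. In particular,
\begin{equation}\label{eq:touch}
\Gm\big[\text{the gas touches the flight before time $t$}\big]\le C\big(\e+t\sup_s\langle v(s)\rangle\big).
\end{equation}
In the same way, under $\Pm$, the collisions of the tagged particle have intensity at most $2\,dt\,\pi(da)\,d\Bc_{v}\,\Gm(d\omega')$, where $\omega'$ is the rest of the gas.

The next estimates are of the type introduced by Grad~\cite{Grad}.

\begin{lem}\label{lem:grad}
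For $\frac1{16}\le\beta\le\frac18$, and for $E\subset\R^d$ with $|E|\le1$,
\begin{gather}
\int e^{|v_*|^2/4}\big(e^{\beta|v'|^2}+e^{\beta|v_*'|^2}+e^{\beta|v_*|^2}\big)\,d\Bc_v\le Ce^{\beta|v|^2},\label{eq:grad}\\
\Bc_v[v'\in E]+\Bc_v[v_*'\in E]+\Bc_v[v_*\in E]\le C\langle v\rangle|E|^{1/d}.\label{eq:unif}
\end{gather}
\end{lem}

\begin{proof}
The terms in $v_*$ are immediate. We have $|v'|^2=|v|^2-(v\cdot\nu)^2+(v_*\cdot\nu)^2$ and $|v_*'|^2\le|v_*|^2+(v\cdot\nu)^2$. After integration in $v_*$, the bound~\eqref{eq:grad} reduces to
\[\int\langle v\cdot\nu\rangle e^{-\beta(v\cdot\nu)^2}d\nu\le C,\qquad\langle v\rangle\int e^{-\beta(|v|^2-(v\cdot\nu)^2)}d\nu\le C\langle v\rangle^{2-d}\le C.\]
In polar coordinates, $v'$ has density at most $C|v'-v|^{2-d}$ under $\Bc_v$. Given $\nu$, the vector $v_*'-v$ is the projection of $v_*-v$ on $\nu^\perp$, so that $v_*'$ has density at most $C\langle v\rangle|v_*'-v|^{-1}$. This gives~\eqref{eq:unif}.
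\end{proof}

\begin{lem}[Spreading of flights]\label{lem:spread}
Let $y_s(u)\in\R^d$, for $0\le s\le2\Lambda$ and $|u|\le3\Lambda$, satisfy $|\partial_sy_s|\le C\Lambda$ and $|y_s(u)-y_s(u')|\ge\frac s2|u-u'|$. Then, for $u$ outside a set of measure $\e^{1/10}$,
\[|y_s(u)|>2\e\quad\text{for all $s\ge\e^{1/4}$},\qquad\big|\{s:|y_s(u)|\le2\e^{1/5}\}\big|\le\e^{1/20}.\]
\end{lem}

\begin{proof}
For fixed $s$, the set $\{u:|y_s(u)|\le r\}$ has measure at most $C\min\{\Lambda,r/s\}^d$. A union bound over a time grid of mesh $\e/\Lambda$ shows that the first property fails on a set of measure at most $C\Lambda^2\e^{3d/4-1}$. By Markov's inequality, the second fails on a set of measure at most $C\Lambda^{d-1}\e^{1/5-1/20}$.
\end{proof}

By~\eqref{eq:flight}, the lemma applies to the relative position of a fixed flight and a flight with initial velocity $u$. For fixed $\nu$, it also applies to the two flights that leave a collision, with $u=v_*$, because $v_*\mapsto v_*'-v'$ is an isometry.

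\subsection{Non-interference}
Let $a\sim\omega$, and run the two evolutions of $\omega$ and of $\omega+a$. The particle $a$ is \emph{marked} from time $0$. A gas particle becomes marked when it collides with a marked particle in either evolution. Unmarked particles move in the same way in both. Let $D_s(a)$ be the set of positions at time $s$, in both evolutions, of the particles marked by then.

Let $a,b\sim\omega$, at most one of them being tagged. We say that they \emph{interfere} in $\omega$ before time $t$ if $\dist(D_s(a),D_s(b))\le\e$ for some $s\in(0,t]$, or if one of the evolutions involved is undefined on $[0,t]$.

\begin{lem}[Superposition]\label{lem:super}
Suppose that $a,b$ do not interfere. In the evolution of $\omega+a+b$, the particles marked by $a$ move as in $\omega+a$, those marked by $b$ as in $\omega+b$, and the others as in $\omega$. The two marked families are disjoint and do not collide with each other. The sets $D_s(a)$ are the same in $\omega+b$ as in $\omega$.
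\end{lem}

\begin{proof}
No particle has both marks, since its position in $\omega$ would belong to both sets. Define a motion as in the statement. A particle $i$ not yet marked by $b$ follows $\omega+a$. Suppose that it collides there with a particle $j$ marked by $b$. Then $j$ is not marked by $a$, hence neither is $i$. The collision therefore occurs in $\omega$ and gives $i$ the mark of $b$, a contradiction. So the partners of $i$ also follow $\omega+a$. The same holds with $a,b$ exchanged. Particles with different marks do not touch, by assumption. The motion is thus the hard-sphere evolution. Finally, particles marked by $a$ have the same collisions in $\omega+b$ as in $\omega$, which gives the last claim.
\end{proof}

Call a pair $(a,b)$ \emph{bad} if, during $(0,\Lambda]$, their flights come within distance $\e$, or spend a time larger than $\e^{1/20}$ within distance $\e^{1/5}$. Call it \emph{good} otherwise. Let $q_t(a,b)$ be the probability that $a,b\sim\omega$ and that they interfere before time $t$. Set $c_0:=\frac1{20d}$ and
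\[W(a,b):=e^{|v_a|^2/8+|v_b|^2/16}+e^{|v_a|^2/16+|v_b|^2/8}.\]

\begin{prop}\label{prop:interf}
There is $C_0=C_0(d)$ such that $q_t(a,b)\le C\e^{c_0}e^{C_0t}W(a,b)$ for all good pairs and all $t\le\Lambda$.
\end{prop}

\begin{proof}
The bound is trivial if one of the speeds exceeds $\Lambda$, so we assume the contrary.

\step1 First collision.
As long as neither flight has touched the gas, only $a$ and $b$ are marked, and they do not interfere. Let $s$ be the first contact time, say between $a$ and $k$. Write $\omega_s=\omega'+k$, and let $a',k'$ be the outgoing states. Suppose that none of the four pairs
\begin{equation}\label{eq:four}
(a',k'),\qquad(a',b_s),\qquad(k',b_s),\qquad(k,b_s)
\end{equation}
interferes in $\omega'$ before time $t-s$. By Lemma~\ref{lem:super}, the sets $D(b)$ can be computed in $\omega'$ instead of $\omega'+k$, and the evolution of $\omega'+a'+k'$ is a superposition.

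The particles marked in $\omega'$ by $k$, $k'$, or $a'$ form a family that is stable under the collisions of $\omega'+k$ and of $\omega'+a'+k'$. Indeed, a collision in one of these evolutions either is a collision of $\omega'$, or involves two particles marked by a state inserted in that evolution. Hence $D(a)\subset D(a')\cup D(k')\cup D(k)$, the last three sets being computed in $\omega'$. It follows that $a,b$ do not interfere. By~\eqref{eq:flux},
\begin{equation}\label{eq:volterra}
q_t(a,b)\le\int_0^t\!\!\int\sum_{\text{pairs in \eqref{eq:four}}}q_{t-s}\;d\Bc_{v_a(s)}\,ds\;+\;(a\leftrightarrow b).
\end{equation}

\step2 The new pairs are rarely bad.
The range $|v_*|>\Lambda$ has negligible measure. The pair $(a',k')$ cannot meet during $(0,\e^{1/4}]$ if its normal relative speed exceeds $\e^{1/5}$. Together with Lemma~\ref{lem:spread}, this gives
\begin{equation}\label{eq:contactbad}
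\Bc_{v_a(s)}\big[(a',k')\text{ is bad}\big]\le C\Lambda\e^{1/10}.
\end{equation}
For the other three pairs, discard the times $s$ at which $a_s,b_s$ are within distance $\e^{1/5}$. These have measure at most $\e^{1/20}$. At the remaining times, the new pair cannot meet during $(0,\e^{1/4}]$. By Lemma~\ref{lem:spread}, it is then bad only if $v'$, $v_*'$, or $v_*$ lies in a set of measure $\e^{1/10}$. That set does not depend on $\nu$, thanks to the factors $2$ in the lemma. By~\eqref{eq:unif}, bad pairs contribute at most $C\e^{c_0}$ to~\eqref{eq:volterra}.

\step3 Conclusion.
By~\eqref{eq:grad} and~\eqref{eq:flight}, the $\Bc_{v_a(s)}$-integral of $W$ on each pair in~\eqref{eq:four} is at most $C(d)W(a,b)$. For the first pair, use conservation of energy to write
\[e^{|v'|^2/8+|v_*'|^2/16}=e^{(|v|^2+|v_*|^2)/16}\,e^{|v'|^2/16},\]
and likewise with $v',v_*'$ exchanged. Let $\bar q(t)\le1$ be the supremum of $q_t/W$ over good pairs. We obtain $\bar q(t)\le C\e^{c_0}+C_0\int_0^t\bar q$, and Gronwall's lemma concludes.
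\end{proof}

\subsection{Reduction to a Markov chain}
We fix the parameters
\[\theta:=\tfrac{c_0}{10},\qquad V:=(\theta\Lambda)^{1/2},\qquad\delta:=\lceil\e^{-c_0/4}\rceil^{-1},\qquad L:=\lceil\theta'\Lambda\rceil,\]
where $\theta'=\theta'(d)>0$ is small. By Proposition~\ref{prop:interf},
\begin{equation}\label{eq:qsmall}
q_{2L}\le C\delta^2\quad\text{for good pairs with speeds at most $3V$.}
\end{equation}
From now on, kicks occur only at multiples of $\delta$.

Let $a$ have speed at most $V$. Let $R(a)$ be the set of gas states whose flight touches that of $a$ at a time $s\in(0,\delta)$, with $|v_*|\le V$ and $(v_a(s)-v_*)\cdot\nu\ge\delta$. Since $|F|\le1$, the two spheres alone have exactly one collision during $[0,\delta]$. On $R(a)$ we have $d\mm=d\Bc_{v_a(s)}ds$, so that $\mm(R(a))\le C\delta V$. The parameters $(s,\nu,v_*)$ that were left out have measure at most $C\delta\e^{\theta/5}$. For $k\in R(a)$, let $a^k,k^a$ be the states at time $\delta$ after this collision. Otherwise, set $a^k:=a_\delta$ and $k^a:=k_\delta$.

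\begin{lem}[One step]\label{lem:step}
Let $a,b$ have speeds at most $V$, and set $R:=R(a)\cup R(b)$. Let $k$ have law $\mm|_R$, completed by the value $\emptyset$. We can couple $k$ with two gases $\omega,\omega'$ of law $\Gm$, with $\omega'$ independent of $k$, so that the following holds for the evolution of $\omega+a$, and likewise for $\omega+b$, outside an event of probability $C\delta\e^{\theta/5}$.
\begin{enumerate}[(i)]
\item During $[0,\delta]$, if $k\in R(a)$, the only collision of $a$ or $k$ is their mutual one. Otherwise $a$ has no collision.
\item During $[\delta,\delta+2L]$, the particles marked by $a^k$ in $\omega'$ have the same motion and collisions as in $\omega'+a^k$. If $k\in R(a)$, the same holds for $k^a$, and the two families are disjoint.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\omega^\circ$ have law $\Gm$ conditioned on having no point in $R$. Its density with respect to $\Gm$ is at most $2$. Take $\omega^\circ$, $k$, and a copy $\tilde k$ of $k$, all independent. Under $\Gm$, two or more points lie in $R$ with probability at most $\mm(R)^2$. Comparing the Gibbs weights with zero and one point in $R$, we see that $\omega^\circ+k$ is within $C(\e+\mm(R)^2)$ of $\Gm$. Up to this error we may take $\omega=\omega^\circ+k$, and let $\omega'$ be the evolution at time $\delta$ of $\omega^\circ+\tilde k$. We may also assume that at most one of $k,\tilde k$ is present.

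If $\omega^\circ$ touches the flight of $a$ or $b$ before time $\delta$, then there is an initial overlap, or the parameters are among those left out of $R$, or the incoming particle has already collided. The last event has probability at most $C\delta V(\e+\delta)$, by~\eqref{eq:flux} and by~\eqref{eq:touch} applied backward in time to that particle. Next, $k$ or $\tilde k$ is present with probability $C\delta V$, and then $\omega^\circ$ touches one of the finitely many additional flights with probability $C\delta V$. Finally, the states $k\in R\setminus R(a)$ that touch or overlap $a$ have measure at most $C(\e+\delta^3)$. This proves~(i).

At time $\delta$, the system is $\omega^\circ_\delta+a^k+k^a$, while $\omega'=\omega^\circ_\delta+\tilde k_\delta$. By Lemma~\ref{lem:super}, item~(ii) holds unless $(a^k,k^a)$ or $(a_\delta,\tilde k_\delta)$ interferes in $\omega_\delta^\circ$. Parametrize $R(a)$ and $R(b)$ by $(s,\nu,v_*)$, and apply Lemma~\ref{lem:spread} in $v_*$ from time $s$ on. These pairs are good unless $s>\delta-\e^{1/4}$ or $v_*$ lies in a set of measure $\e^{1/10}$. We conclude by~\eqref{eq:qsmall}.
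\end{proof}

For two tagged states, the \emph{reduced chain} is obtained by repeating the step $(a,b)\mapsto(a^k,b^k)$. It is killed when a speed exceeds $V$. A step with $k\ne\emptyset$ is a \emph{draw}, and the draw is \emph{shared} if $k\in R(a)\cap R(b)$. Expanding $P_\delta$ according to the number of jumps, we find that $a^k$ has law within $C\delta\e^{\theta/5}$ of $P_\delta(a,\cdot)$, and that
\begin{equation}\label{eq:product}
\big\|\operatorname{Law}(a^k,b^k)-P_\delta(a,\cdot)\otimes P_\delta(b,\cdot)\big\|\le C\delta\e^{\theta/5}+C\mm(R(a)\cap R(b)).
\end{equation}

\begin{cor}\label{cor:chain}
Let $a,b$ be random tagged states, independent of $\omega$, each with law within $C\e$ of $\pi$. Up to time $2L$, and outside an event of probability $C\e^c$, the reduced chain survives, has at most $\Lambda^2$ draws, and can be coupled so as to give the states at times in $\delta\N$ and the collisions of the tagged particles in $\omega+a$ and $\omega+b$.
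\end{cor}

\begin{proof}
Iterate Lemma~\ref{lem:step}. The number of draws is dominated by a binomial variable with mean $CLV\ll\Lambda^2$. To estimate the killing, compare each marginal with the stationary process generated by $\Gc$. That process exceeds speed $V$ only if it starts from, or jumps to, a speed larger than $V-1$. This has probability at most $CLe^{-V^2/4}$.
\end{proof}

\section{Formal limit and main obstruction}\label{sec:formal}

If the tagged particle were the Markov process~\eqref{eq:gen}, Theorem~\ref{th:main} would follow from a Hilbert expansion. We record this expansion first. We then explain what stands in the way of the Markov property.

\subsection{Drift-diffusion expansion}

\begin{lem}\label{lem:hilbert}
Let $\|\phi\|_{C^4}\le1$, and set $\phi_t:=e^{\ell^{-2}(t_1-t)\Ac}\phi$ for $t\le t_1$. Then $\|\phi_t\|_{C^4}\le C\Lambda^C$, and there are functions $\psi_t(x,v)$ such that
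\[|\psi_t-\phi_t(\tfrac x\ell)|+|\nabla_v\psi_t|\le C\Lambda^C\ell^{-1},\qquad\|(\partial_t+\Gc)\psi_t\|_{L^1(\pi)}\le C\Lambda^C\ell^{-3}.\]
\end{lem}

\begin{proof}
For $\tau\le(1+h)^{-2}$, the operator $e^{\tau\Ac}$ is bounded on $C^4$, as is seen by differentiating the flow of~\eqref{eq:sde}. For larger $\tau$, use the maximum principle and interior parabolic estimates at scale $(1+h)^{-1}$. This gives the bound on $\phi_t$.

In the variable $y=x/\ell$, we have $\Gc=\Lc+\ell^{-1}\mathcal T$ with $\mathcal T:=v\cdot\nabla_y-h\nabla U\cdot\nabla_v$. Let $\chi:=(-\Lc)^{-1}v$. By isotropy and an integration by parts,
\[\int\nabla_v\chi\,M=\int v\otimes\chi\,M=\kappa\Id.\]
This identity is the source of Einstein's relation. It shows that $\psi^1:=\chi\cdot\nabla\phi_t$ satisfies $\int\mathcal T\psi^1M\,dv=\Ac\phi_t$. We can therefore set $\psi^2:=(-\Lc)^{-1}(\mathcal T\psi^1-\Ac\phi_t)$. In $(\partial_t+\Gc)(\phi_t+\ell^{-1}\psi^1+\ell^{-2}\psi^2)$, the terms of order $\ell^{-1}$ and $\ell^{-2}$ cancel. By Lemma~\ref{lem:poisson}, the remainder is at most $C\Lambda^C\ell^{-3}\langle v\rangle^C$. Finally, multiply the two correctors by a smooth cutoff at $|v|\simeq\Lambda$. This changes the remainder by at most $\e$ in $L^1(\pi)$.
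\end{proof}

\subsection{Dispersion and focusing}\label{sec:focus}
Let $\xi(t)=(\xi_i(t))_i$ be an infinitesimal variation of the positions along a trajectory, and set $Q:=\xi\cdot\dot\xi$. Between collisions,
\begin{equation}\label{eq:Qfree}
\dot Q=|\dot\xi|^2+\xi_0\cdot\nabla F(x_0)\xi_0.
\end{equation}
Consider a collision $e$ between $i$ and $j$, with $x_j-x_i=\e\nu$ and incoming relative velocity $w_e=v_i-v_j$. Write $\xi_{ji}:=\xi_j-\xi_i$. The variation delays the collision by $d_e$ and changes $\e\nu$ by $u_e$, where
\[d_e:=\frac{\xi_{ji}\cdot\nu}{w_e\cdot\nu},\qquad u_e:=\xi_{ji}-d_ew_e\in\nu^\perp.\]
Let $f:=\ddot x_j-\ddot x_i$, which vanishes unless the tagged particle is involved. Differentiating the collision law, with $R_\nu:=\Id-2\nu\otimes\nu$, we find
\[\xi_{ji}^+=R_\nu\xi_{ji},\qquad\dot\xi_{ji}^+=R_\nu\dot\xi_{ji}+\tfrac2\e\big((w_e\cdot u_e)\nu+(w_e\cdot\nu)u_e\big)-2(f\cdot\nu)d_e\nu.\]
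The variation of the center of mass is continuous. Hence $\xi^+=R_e\xi$ for an orthogonal map $R_e$, and
\begin{equation}\label{eq:Qjump}
Q^+-Q=J_e+(w_e\cdot\nu)(f\cdot\nu)\,d_e^2,\qquad J_e:=\tfrac1\e(w_e\cdot\nu)|u_e|^2\ge0.
\end{equation}
On an interval $[0,T]$, the growth of $Q$ is thus at least $\Ec-\Nc$, where
\[\Ec:=\int_0^T|\dot\xi|^2+\sum_eJ_e,\qquad\Nc:=\|\nabla F\|_\infty\int_0^T|\xi_0|^2+\|F\|_\infty\sum_{e\ni0}(w_e\cdot\nu_e)\,d_e^2.\]

Without the force, $Q$ increases. A trajectory is then determined stably by its initial and final positions, which is what shadowing needs. With the force, we must prove $\Nc\le\frac12\Ec$ for variations that vanish at the endpoints. The Poincar\'e inequality in time only gives $\int|\xi_0|^2\le T^2\Ec$. As $\|\nabla F\|_\infty\simeq h\ell^{-2}$ and $T\ge\ell^2$, this falls short by a factor at least $h\ell^2$. We shall replace $T^2$ by $\Lambda^2$. The reason is that $J_e$ forces colliding particles to share their transverse displacement, so that the tagged particle cannot move without dragging many others along.

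\section{Shadowing on polynomial timescales}\label{sec:shadow}

Let $T$ be a multiple of $L$ with $\ell^{21/10}\le T\le2\ell^{21/10}$. Given vectors $\zeta_1,\zeta_2,\ldots$, the \emph{kicked dynamics} starts from $\Pm$ and adds $\zeta_n$ to the velocity of the tagged particle at each time $nL<T$. We write $\tilde z=(\tilde x_0,\tilde v_0)$ for its tagged particle. The goal of this section is the following.

\begin{prop}\label{prop:shadow}
If $\alpha_0$ is small enough, there is $K=K(d)$ such that, for all kicks with $|\zeta_n|\le\eta:=\e^K$,
\[|\E H(x_0)-\E H(\tilde x_0)|\le C\ell^{-1/2}\]
for every functional $H$ on $C([0,T];\T_\ell^d)$ that is bounded by $1$ and $1$-Lipschitz.
\end{prop}

\subsection{Averaging along the collision graph}\label{sec:pin}
For a collision $e$ between $i$ and $j$ with $w_e\cdot\nu\ge1$, let $\Pi_e$ be the orthogonal projection onto the vectors that have components $(u,-u)$ on $(i,j)$, with $u\perp w_e$, and no other components. Set $\Pi_e:=0$ for the other collisions. Since $u_e$ and $\xi_{ji}$ have the same projection on $w_e^\perp$,
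\begin{equation}\label{eq:PiJ}
|\Pi_e\xi|^2\le J_e.
\end{equation}
Let $S_{s,t}$ be the chronological product of the contractions $R_e(\Id-\Pi_e)$ over the collisions in $(s,t]$. Given a state $a$, place a unit vector $p\in\R^d$ on that particle, compute $S$ along the evolution of $\omega+a$, and define
\[\Gamma_t(a):=\sup_{|p|=1}\E|S_{0,t}\,p|^2.\]
The integrand is understood to be zero if $a\not\sim\omega$ or if the evolution is undefined.

\begin{lem}\label{lem:decay}
For every state $a$ without kick, $\Gamma_L(a)\le C\e^ce^{|v_a|^2/8}$.
\end{lem}

\begin{proof}
The vector $S_{0,t}p$ is carried by the particles marked by $a$. A first collision splits $p$ into two vectors $p',p_*'$. Denoting by $p^\perp$ the projection of $p$ on $(v-v_*)^\perp$, we have
\[|p'|^2+|p_*'|^2=1-\tfrac12|p^\perp|^2\mathbf 1_{(v-v_*)\cdot\nu\ge1}.\]
For $|v_a|\le V$ and $t\le L$, Lemma~\ref{lem:step} with $b=a$ and $R=R(a)$ gives
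\begin{equation}\label{eq:Gamma}
\Gamma_{t+\delta}(a)\le(1-\mm(R))\Gamma_t(a_\delta)+\sup_{|p|=1}\int_R\big(|p'|^2\Gamma_t(a^k)+|p_*'|^2\Gamma_t(k^a)\big)\,d\mm+C\delta\e^{\theta/5}.
\end{equation}

We look for a supersolution. The loss $\int(1-|p'|^2-|p_*'|^2)\,d\Bc_v$ is nonnegative, and it is bounded below uniformly in $p$ when $v$ stays in a compact set. Next, $|v'|\le|v-(v\cdot\nu)\nu|+|v_*|$ and $|v_*'|\le|v\cdot\nu|+|v_*|$, so that
\[\int\big(\max\{|v'|,|v_*'|\}-|v|\big)\,d\Bc_v\le C(d)-c|v|^2.\]
Hence, for $g(v):=1+\beta|v|$ with $\beta=\beta(d)>0$ small enough,
\[\int\big(|p'|^2g(v')+|p_*'|^2g(v_*')-g(v)\big)\,d\Bc_v\le-2c\,g(v).\]
The force and the parameters left out of $R$ perturb this by $o(1)$ for $|v|\le V$. Using also~\eqref{eq:grad}, we deduce from~\eqref{eq:Gamma}, by induction on $t\in\delta\N\cap[0,L]$,
\[\Gamma_t(a)\le e^{-ct}g(v_a)+\e^{\theta/8}e^{C_1t}e^{|v_a|^2/8},\]
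with $C_1=C_1(d)$. For $|v_a|>V$ this bound is trivial, as its last term exceeds $1$. It remains to take $t=L$, with $\theta'$ so small that $C_1\theta'\le\theta/16$.
\end{proof}

\subsection{Poincar\'e inequality}
We consider piecewise $C^1$ functions $\xi$ on $[0,T]$ that are transformed by $R_e$ at each collision and may have finitely many other jumps. Let $\rr$ be any upper bound for $|\xi(T)|$ plus the total size of these other jumps. The quantities $\Ec$ and $\Nc$ make sense for such functions.

\begin{prop}\label{prop:poincare}
If $\alpha_0$ is small enough, then outside an event of $\Pm$-probability $C\ell^{-1/2}$, all such functions satisfy $\Nc\le\frac12\Ec+\e^{-1}\rr^2$.
\end{prop}

\begin{proof}
\step1 Pointwise bound.
Let $\Ec_t$ be the part of $\Ec$ that comes from $(t,t+L]\cap[0,T]$. Since the maps $R_e$ are isometries,
\begin{equation}\label{eq:trivial}
|\xi(t)|\le\rr+(T-t)^{1/2}\Big(\int_t^T|\dot\xi|^2\Big)^{1/2}.
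\end{equation}
Let $t\le T-L$, let $p$ be a unit vector, and set $p(s):=S_{t,s}p$. At a collision,
\[p\cdot\xi=p^+\cdot\xi^++\Pi_ep\cdot\Pi_e\xi,\qquad|p^+|^2=|p|^2-|\Pi_ep|^2.\]
The second identity gives $\sum_e|\Pi_ep|^2\le1$. By~\eqref{eq:PiJ} and the Cauchy--Schwarz inequality,
\[|p\cdot\xi(t)|\le|p(t+L)|\,|\xi(t+L)|+\big((L+1)\Ec_t\big)^{1/2}+\rr.\]
Let $\gamma_i(t)\le d$ be the sum of $|S_{t,t+L}p|^2$ over an orthonormal basis of vectors $p$ placed on particle $i$. With~\eqref{eq:trivial}, we obtain
\begin{equation}\label{eq:pin}
|\xi_i(t)|^2\le C\big(L\Ec_t+\gamma_i(t)\,T\Ec+\rr^2\big).
\end{equation}
For $t>T-L$, this follows directly from~\eqref{eq:trivial}.

\step2 The good event.
For a collision $e$ of the tagged particle, let $\gamma_e$ be the sum of $\gamma_i$ over the two partners just after $e$. We require
\begin{enumerate}[(a)]
\item $\int_0^T\gamma_0(t)\,dt+\sum_{e\ni0}\gamma_e\le\ell^{-4}$;
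\item $|w_e|\ge\ell^{-9/10}$ for all $e\ni0$;
\item the tagged particle has at most $\Lambda^2$ collisions in each interval of length $L$.
\end{enumerate}
By stationarity and Lemma~\ref{lem:decay}, $\E\gamma_0(t)\le C\e^c$. By the bound on the intensity of collisions and Lemma~\ref{lem:super},
\[\E\sum_{e\ni0}\gamma_e\le CT\iint\big(\Gamma_L(a')+\Gamma_L(k')+q_L(a',k')\big)\,d\Bc_v\,d\pi\le CT\e^c,\]
where we used Lemma~\ref{lem:decay}, Proposition~\ref{prop:interf}, and~\eqref{eq:contactbad}. So (a) fails with probability at most $C\ell^4T\e^c$. By Corollary~\ref{cor:chain}, applied on the intervals $[nL,(n+2)L]$, item (c) fails with probability at most $CT\e^c$. Both bounds are at most $C\ell^{-1}$ if $\alpha_0\le c/8$. Finally, the expected number of collisions that violate (b) is at most $CT\ell^{-9(d+1)/10}\le C\ell^{-3/5}$.

\step3 Conclusion.
Since $|w_e||d_e|\le|\xi_{ji}|+|u_e|$, property (b) gives
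\[(w_e\cdot\nu_e)\,d_e^2\le2\ell^{9/10}|\xi_{ji}|^2+2\e\ell^{9/5}J_e.\]
We estimate $|\xi_{ji}|=|\xi_{ji}^+|$ and $|\xi_0|$ by~\eqref{eq:pin}. We have $\int\Ec_t\,dt\le L\Ec$, and (c) gives $\sum_{e\ni0}\Ec_{t_e}\le\Lambda^2\Ec$. As $\|F\|_\infty\le Ch/\ell$ and $\|\nabla F\|_\infty\le Ch/\ell^2$, we arrive at
\[\Nc\le Ch\big(L^2\ell^{-2}+L\Lambda^2\ell^{-1/10}+T\ell^{-4}+\e\ell\big)\,\Ec+Ch\Lambda^2T\rr^2.\]
The coefficient of $\Ec$ tends to zero, and that of $\rr^2$ is at most $\e^{-1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:shadow}}
We work at a fixed number of particles and write $Z=(X,\dot X)$ for the state of the whole system. A quantity is called \emph{polynomial} if it is at most $\e^{-A}$ with $A=A(d)$.

\step1 Regular orbits.
Set $\bar v:=\e^{-2d}$, and let $\sigma$ be a small time step with $1/\sigma\in\N$. Call an orbit \emph{regular} if it has fewer than $\bar v$ particles, if $|\dot X|<\bar v$ throughout, and if at each time in $\sigma\N\cap[0,T]$:
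\begin{enumerate}[$\bullet$]
\item all distances exceed $\e+\sigma^2$;
\item at most one pair is within distance $\e+5\bar v\sigma$, and the radial relative velocity of that pair exceeds $\sigma^{1/2}$ in modulus.
\end{enumerate}
By Markov's inequality and conservation of energy, the bounds by $\bar v$ fail with probability at most $C\e$. The correlation functions of $\Gm$ are bounded by those of the Poisson process. By stationarity, the other conditions thus fail at a given time with probability at most $\e^{-A}\sigma^{3/2}$, with $A$ independent of $\sigma$. We fix $\sigma$ as a large power of $\e$, so that orbits are regular outside an event of probability $C\e$.

In each step of a regular orbit, only the close pair can collide. Its radial velocity changes by $O(\bar v^2\sigma/\e)\ll\sigma^{1/2}$ apart from the reflection. So there is at most one collision, it is transversal, and it occurs at least $\sigma^2/(3\bar v)$ away from the ends of the step. The same pattern persists in a $\sigma^4$-neighborhood of the state at the start of the step. By the implicit function theorem, the time-$\sigma$ map $\Phi$ is smooth there, with polynomial first and second derivatives.

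\step2 The linear boundary value problem.
Set $m:=T/\sigma$. Near a sampled regular orbit $\mathbf Z=(Z_0,\ldots,Z_m)$, define in local coordinates
\[\Fc(\mathbf Z):=\big(X_0,\,X_m,\,(Z_{k+1}-\Phi(Z_k))_{0\le k<m}\big).\]
Source and target have the same, polynomial, dimension. We claim that $D\Fc(\mathbf Z)$ has a polynomial inverse on the event of Proposition~\ref{prop:poincare}.

A tangent vector is a variation $(\xi,\dot\xi)$ that solves the linearized equations except for jumps at the grid times. Its image under $D\Fc$ consists of $\xi(0)$, $\xi(T)$, and these jumps. Let $\rr$ be the sum of their norms, and let $S$ be the maximum of $|(\xi,\dot\xi)|$ over the grid. Summing~\eqref{eq:Qfree} and~\eqref{eq:Qjump}, we get $\Ec-\Nc\le C\rr(S+\rr)$. Proposition~\ref{prop:poincare} then gives
\[\Ec\le C\e^{-1}\rr(S+\rr).\]
By~\eqref{eq:trivial}, $|\xi|\le\rr+(T\Ec)^{1/2}$. Each step begins with a collision-free interval of length $\sigma^2/(3\bar v)$, on which $|\ddot\xi|\le|\xi|$. So $\Ec$ also controls $\dot\xi$ at the start of each step, and the value at time $T$ follows from the bound on $D\Phi$. Thus $S\le\e^{-A}(\rr+\Ec^{1/2})$. The two estimates together bound $S/\rr$ by a polynomial, as claimed.

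\step3 The shadowing map.
Choose a polynomial $P\ge\e^{-1}$ that strictly exceeds $T$, the dimension, $\sigma^{-4}$, and the above bounds on $D\Fc^{-1}$ and $D^2\Fc$. Let $\mathcal O$ be the open set of initial data whose orbit is regular and satisfies $\|D\Fc^{-1}\|<P$. Then $\Pm(\mathcal O^c)\le C\ell^{-1/2}$. Choose $K$ so that $\eta\le P^{-10}$.

Let $Z_0\in\mathcal O$. By the inverse function theorem, $\Fc$ is injective on the ball of radius $P^{-3}$ around $\mathbf Z$. This ball contains a point $\tilde{\mathbf Z}$ with the same $X_0,X_m$, whose jumps $\tilde Z_{k+1}-\Phi(\tilde Z_k)$ are the prescribed kicks, and $|\tilde{\mathbf Z}-\mathbf Z|\le2P^{-8}$. It is the kicked orbit issued from $\Theta(Z_0):=\tilde Z_0$. Its positions stay within $\e$ of the original ones at all times.

The map $\Theta$ is $C^1$. It is also injective: two orbits with the same image are close to each other and have the same value of $\Fc$, so they coincide. The change of variables from $\mathbf Z$ to $Z_0$ and the jumps is triangular with Jacobian $1$. Hence $|\det D\Fc|$ is the Jacobian of $Z_0\mapsto(X_0,X_m)$ at fixed jumps, and
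\[|\det D\Theta(Z_0)|=\frac{|\det D\Fc(\mathbf Z)|}{|\det D\Fc(\tilde{\mathbf Z})|}=1+O(P^3|\tilde{\mathbf Z}-\mathbf Z|)=1+O(\e).\]
The Gibbs densities at $Z_0$ and $\Theta(Z_0)$ also have ratio $1+O(\e)$. The image of $\Pm|_{\mathcal O}$ under $\Theta$ is therefore at most $(1+C\e)\Pm$, and so it is within $C\ell^{-1/2}$ of $\Pm$. The proposition follows.\qed

\section{Markovian limit of the kicked dynamics}\label{sec:markov}

We now take the kicks independent and uniform in the ball of radius $\eta$. Proposition~\ref{prop:shadow} still holds after averaging over them. Each kick moves $\Pm$ by at most $C\eta$, so the law of the kicked system remains within $CT\eta\le\e$ of $\Pm$.

\subsection{Separation of two copies}

\begin{lem}\label{lem:sep}
Start the reduced chain from two tagged states with the same position and with velocities at distance at least $\e^{K+1}$, and let both receive the same kick at time $L$. Then the expected number of shared draws during $[L,2L]$ is at most $C\e^c$.
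\end{lem}

\begin{proof}
Set $y:=x_b-x_a$, $w:=v_b-v_a$, $\varrho:=|y|+|w|$, and $\gamma:=\delta^{1/3}$.

\step1 Flights.
Between draws, $\dot y=w$ and $|\dot w|\le\Lambda^{-3}|y|$. So $\varrho$ changes by a factor at most $C\Lambda$ between consecutive draws. If $|y|\le\gamma\varrho$ at some time, then $w$ is constant up to a relative error $o(1)$ over the whole flight. The time spent in the region $|y|\le\gamma\varrho$ is thus at most $C\gamma$ per flight.

\step2 Exceptional draws.
Let $k\in R(a)$ have parameters $(s,\nu,v_*)$, and evaluate $y,w,\varrho,v_a,v_b$ on the undeflected flights at time $s$. Call the draw exceptional if one of the following holds:
\[|y|\le\gamma\varrho,\qquad(v_a-v_*)\cdot\nu\le\gamma,\qquad\dist(v_*-v_b,\R y)\le\gamma,\qquad|v_a'-v_b|\le\gamma.\]
Make the symmetric definition for $k\in R(b)$. Draws occur at rate at most $CV$. By Step~1 and~\eqref{eq:unif}, the expected number of exceptional draws up to time $2L$ is at most $C\Lambda^C\gamma\le C\e^c$.

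\step3 Other draws.
After a non-exceptional draw that is not shared, $\varrho\ge\gamma/2$. Consider now a non-exceptional shared draw, and let $\tilde s,\tilde\nu$ be the time and normal of the contact with $b$. Let $\bar v_b$ be the mean velocity of the flight of $b$ between $s$ and $\tilde s$, so that $|\bar v_b-v_b|\le\delta$. Then
\[\e(\nu-\tilde\nu)=y-(\tilde s-s)(v_*-\bar v_b).\]
The vector $v_*-\bar v_b$ has length at most $3V$ and lies at distance at least $\gamma/2$ from $\R y$. Hence $\e|\nu-\tilde\nu|\ge\gamma|y|/(6V)$, and
\[\varrho+|\tilde s-s|\le CV\gamma^{-2}\e|\nu-\tilde\nu|.\]
The two copies receive impulses $-\lambda\nu$ and $-\tilde\lambda\tilde\nu$, with $\lambda\ge\gamma$ and $\tilde\lambda\ge0$. Their difference has length $I\ge\frac\gamma2|\nu-\tilde\nu|$. It follows that
\[\varrho+V|\tilde s-s|\le CV^2\gamma^{-3}\e I\le\tfrac12\e^{1/2}I.\]
At the end of the step, we therefore have
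\[|w|\ge I-C\big(\varrho+V|\tilde s-s|+\delta I\big)\ge\tfrac12I\ge\e^{-1/2}\varrho.\]
Since $|w|\le CV$, such a draw is only possible if $\varrho\le CV\e^{1/2}$.

\step4 Conclusion.
Suppose that no draw is exceptional. Each shared draw, together with the next flight, multiplies $\varrho$ by at least $\e^{-1/3}$. After a draw that is not shared, we have $\varrho\ge\gamma/(C\Lambda)$ until the next draw, which thus cannot be shared either. So only the first $3K+3$ draws can be shared. While the chain is alive, each step is a draw with probability at least $c\delta$. The probability that it is alive at time $L$ with fewer than $3K+3$ draws is then at most $Ce^{-cL/2}$. Hence a shared draw occurs after time $L$ with probability at most $C\e^c$. The binomial bound on the number of draws turns this into the stated bound on the expectation.
\end{proof}

\subsection{Loss of memory}
Let $\mathcal H_n$ be the $\sigma$-algebra generated by the initial data and by $\zeta_1,\ldots,\zeta_{n-1}$. It determines the whole system up to time $nL$, just before the kick.

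\begin{prop}\label{prop:memory}
For $1\le n\le T/L-2$ and for every bounded measurable $\psi$,
\[\E\Big|\E\Big[\psi\big(\tilde z((n+2)L^-)\big)-P_L\psi\big(\tilde z((n+1)L^+)\big)\,\Big|\,\mathcal H_n\Big]\Big|\le C\e^c\|\psi\|_\infty.\]
\end{prop}

\begin{proof}
Assume $\|\psi\|_\infty\le1$, and call $\Delta$ the difference inside the conditional expectation. We may condition on $\zeta_{n+1}$ as well. By the Cauchy--Schwarz inequality, the square of the left-hand side is at most $\E[\Delta\Delta']$, where $\Delta'$ is computed from the same state and the same $\zeta_{n+1}$, with an independent copy of $\zeta_n$.

Up to an error $C\e$, the state at time $nL^-$ has law $\pi\otimes\Gm$, and the two copies of $\zeta_n$ are at distance at least $\e^{K+1}$. By Corollary~\ref{cor:chain}, we may compute $\E[\Delta\Delta']$ on the reduced chain, with an error $C\e^c$. By~\eqref{eq:product} and Lemma~\ref{lem:sep}, we may then replace the chain, after the common kick, by two conditionally independent Markov processes with generator $\Gc$, again with an error $C\e^c$. For these, $\Delta$ and $\Delta'$ are conditionally independent and centered.
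\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Normalize $\|\phi_i\|_{C^4}=1$. By Proposition~\ref{prop:shadow}, we may replace $y_\e$ by $\tilde y(\tau):=\ell^{-1}\tilde x_0(\ell^2\tau)$. The case $p=0$ holds because $\tilde y(\tau_0)$ has law within $\e$ of that of $Y(\tau_0)$.

Let $p\ge1$, and set $t_i:=\ell^2\tau_i$ and $H:=\prod_{i<p}\phi_i(\tilde y(\tau_i))$. Apply Lemma~\ref{lem:hilbert} to $\phi=\phi_p$, with final time $t_p$. As $P_s$ preserves $\pi$, Dynkin's formula gives
\[\|P_L\psi_{t+L}-\psi_t\|_{L^1(\pi)}\le C\Lambda^C\ell^{-3}L.\]
If $nL>t_{p-1}$, then $H$ is $\mathcal H_n$-measurable. If also $(n+2)L\le t_p$, Proposition~\ref{prop:memory} yields
\[\Big|\E\Big[H\Big(\psi_{(n+2)L}\big(\tilde z((n+2)L^+)\big)-\psi_{(n+1)L}\big(\tilde z((n+1)L^+)\big)\Big)\Big]\Big|\le C\e^c+C\Lambda^C\ell^{-3}L.\]
Here we used that the last kick changes $\psi$ by at most $\eta$, and that $\tilde z$ has law within $\e$ of $\pi$.

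We sum over $n$. The intervals left out near $t_{p-1}$ and $t_p$ have length at most $2L$. On them, $\tilde y$ moves by at most $C\Lambda/\ell$ in expectation. We may also replace $\psi_t$ by $\phi_t$ at the endpoints, at cost $C\Lambda^C/\ell$. Provided that $\alpha_0\le c/8$, we obtain
\[\Big|\E\big[H\phi_p(\tilde y(\tau_p))\big]-\E\big[H\,(e^{(\tau_p-\tau_{p-1})\Ac}\phi_p)(\tilde y(\tau_{p-1}))\big]\Big|\le C\Lambda^C\big(T\e^c+T\ell^{-3}+\ell^{-1}\big),\]
which is at most $C\Lambda^C\ell^{-9/10}$. The function $\phi_{p-1}\,e^{(\tau_p-\tau_{p-1})\Ac}\phi_p$ has $C^4$ norm at most $C\Lambda^C$. Iterating $p$ times and using the Markov property of $Y$, we get a total error $C\Lambda^{Cp}\ell^{-9/10}\le C\ell^{-1/2}$.\qed

\subsection{Proof of Corollary~\ref{cor:kramers}}
Let $\rho_h$ be the probability measure proportional to $e^{-hU}dy$. We use the following result of~\cite{HKN} (see also~\cite{BGK}). Under our assumptions on $U$, as $h\to\infty$, the spectrum of $-\Ac$ on $L^2(\rho_h)$ consists of the simple eigenvalue $0$, a simple eigenvalue $\lambda_h(1+o(1))$, and a part that stays bounded away from zero.

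By Laplace's method,
\[\int\varphi^2\,d\rho_h\sim\int\varphi\,d\rho_h\to0,\qquad\int|\nabla\varphi|^2\,d\rho_h=o\Big(\int\varphi^2\,d\rho_h\Big).\]
The components of $\varphi/\|\varphi\|_{L^2(\rho_h)}$ on the constants and on the upper part of the spectrum thus tend to zero. This proves the stated limit with $Y$ in place of $y_\e$. The assumption on $h$ ensures that $\tau/\lambda_h\le\ell^{1/10}$ for small $\e$, and that $\int\varphi\,d\rho_h\ge C^{-1}\ell^{-1/11}$. The error $C\ell^{-1/2}$ in Theorem~\ref{th:main} is therefore negligible.\qed

\appendix
\section{Regularity of the correctors}

\begin{lem}\label{lem:poisson}
Let $g$ be smooth, with all derivatives of polynomial growth, and let $\int gM=0$. Then $-\Lc\chi=g$ has a solution in the same class with $\int\chi M=0$.
\end{lem}

\begin{proof}
Denoting by $M_1$ the one-dimensional Gaussian density, we have
\[\Lc\chi(v)=\int\!\!\int_0^\infty\lambda M_1(v\cdot\nu-\lambda)\big(\chi(v-\lambda\nu)-\chi(v)\big)\,d\lambda\,d\nu.\]
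The jump kernel has a density that is bounded below on compact sets, and $\Lc\langle v\rangle^k\le C_k-c_k\langle v\rangle^k$ for all $k\ge2$. By Harris' theorem~\cite{MT}, $e^{t\Lc}$ converges exponentially to equilibrium in the norm $\|\langle v\rangle^{-k}\cdot\|_\infty$. Hence a solution $\chi$ exists, and any polynomially bounded solution satisfies
\[\Big\|\langle v\rangle^{-k}\Big(\chi-\int\chi M\Big)\Big\|_\infty\le C_k\|\langle v\rangle^{-k}g\|_\infty.\]
A difference quotient of $\chi$ solves the same type of equation. Its right-hand side is the difference quotient of $g$, plus the above integral applied to a translate of $\chi$, with $M_1$ replaced by its difference quotient. This right-hand side has polynomial growth, uniformly in the increment. The mean of the difference quotient is bounded too, as is seen by moving the difference onto $M$. So $\nabla\chi$ has polynomial growth. Higher derivatives follow by induction.
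\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} D.~Aldous and D.~Lanoue. A lecture on the averaging process. \emph{Probab. Surv.} 9, 2012.
\bibitem{Alexander} R.~K. Alexander. \emph{The infinite hard-sphere system}. PhD thesis, University of California, Berkeley, 1975.
\bibitem{BLLS} H.~van Beijeren, O.~E. Lanford, J.~L. Lebowitz, and H.~Spohn. Equilibrium time correlation functions in the low-density limit. \emph{J. Stat. Phys.} 22, 1980.
\bibitem{BGSR} T.~Bodineau, I.~Gallagher, and L.~Saint-Raymond. The Brownian motion as the limit of a deterministic system of hard-spheres. \emph{Invent. Math.} 203, 2016.
\bibitem{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond, and S.~Simonella. Long-time correlations for a hard-sphere gas at equilibrium. \emph{Comm. Pure Appl. Math.} 76, 2023.
\bibitem{BS} E.~Bolthausen and A.-S. Sznitman. On the static and dynamic points of view for certain random walks in random environment. \emph{Methods Appl. Anal.} 9, 2002.
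\bibitem{BGK} A.~Bovier, V.~Gayrard, and M.~Klein. Metastability in reversible diffusion processes II. \emph{J. Eur. Math. Soc.} 7, 2005.
\bibitem{CD} P.~Calderoni and D.~D\"urr. The Smoluchowski limit for a simple mechanical model. \emph{J. Stat. Phys.} 55, 1989.
\bibitem{CIP} C.~Cercignani, R.~Illner, and M.~Pulvirenti. \emph{The mathematical theory of dilute gases}. Springer, 1994.
\bibitem{DHM} Y.~Deng, Z.~Hani, and X.~Ma. Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory. arXiv:2503.01800.
\bibitem{DGL} D.~D\"urr, S.~Goldstein, and J.~L. Lebowitz. A mechanical model of Brownian motion. \emph{Comm. Math. Phys.} 78, 1981.
\bibitem{Einstein} A.~Einstein. \"Uber die von der molekularkinetischen Theorie der W\"arme geforderte Bewegung von in ruhenden Fl\"ussigkeiten suspendierten Teilchen. \emph{Ann. Phys.} 17, 1905.
\bibitem{FKM} G.~W. Ford, M.~Kac, and P.~Mazur. Statistical mechanics of assemblies of coupled oscillators. \emph{J. Math. Phys.} 6, 1965.
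\bibitem{Fougeres} F.~Foug\`eres. About a nonideal Rayleigh gas mixture model. arXiv:2605.19694.
\bibitem{Grad} H.~Grad. Asymptotic theory of the Boltzmann equation II. In \emph{Rarefied Gas Dynamics}, Academic Press, 1963.
\bibitem{HKN} B.~Helffer, M.~Klein, and F.~Nier. Quantitative analysis of metastability in reversible diffusion processes via a Witten complex approach. \emph{Mat. Contemp.} 26, 2004.
\bibitem{KS} A.~Katok and J.-M. Strelcyn. \emph{Invariant manifolds, entropy and billiards; smooth maps with singularities}. Springer, 1986.
\bibitem{Kifer} Y.~Kifer. \emph{Random perturbations of dynamical systems}. Birkh\"auser, 1988.
\bibitem{Kramers} H.~A. Kramers. Brownian motion in a field of force and the diffusion model of chemical reactions. \emph{Physica} 7, 1940.
\bibitem{Lanford} O.~E. Lanford. Time evolution of large classical systems. In \emph{Lecture Notes in Physics} 38, Springer, 1975.
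\bibitem{LR} J.~L. Lebowitz and H.~Rost. The Einstein relation for the displacement of a test particle in a random environment. \emph{Stochastic Process. Appl.} 54, 1994.
\bibitem{LT} C.~Lutsko and B.~T\'oth. Invariance principle for the random Lorentz gas---beyond the Boltzmann--Grad limit. \emph{Comm. Math. Phys.} 379, 2020.
\bibitem{MT} S.~P. Meyn and R.~L. Tweedie. Stability of Markovian processes III. \emph{Adv. Appl. Probab.} 25, 1993.
\bibitem{NZ} X.~X. Nguyen and H.~Zessin. Integral and differential characterizations of the Gibbs process. \emph{Math. Nachr.} 88, 1979.
\bibitem{Poupaud} F.~Poupaud. Diffusion approximation of the linear semiconductor Boltzmann equation: analysis of boundary layers. \emph{Asymptotic Anal.} 4, 1991.
\bibitem{SC} Ya.~G. Sinai and N.~I. Chernov. Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls. \emph{Russian Math. Surveys} 42, 1987.
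\bibitem{Wojtkowski} M.~Wojtkowski. Invariant families of cones and Lyapunov exponents. \emph{Ergodic Theory Dynam. Systems} 5, 1985.
\end{thebibliography}

\end{document}
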